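\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The random connection model and pivotal sites of random networks: two derivatives of the cluster density at every intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}
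\maketitle

\begin{abstract}
\noindent
The cluster density of a percolation model is its mean number of finite components per unit volume. It is a classical prediction that this function is twice differentiable at the critical point. We prove this for every stationary marked random connection model, in every dimension and without assumptions on the connection function, and also for site, bond and long-range percolation on $\Z^d$. The second derivative is H\"older continuous with a universal exponent. The proof rests on an inequality for percolation on arbitrary finite graphs: among $m$ sites, the expected number that are pivotal for the connections between $N$ terminals is at most $CN^{1/2+\eps}m^{1/2-\eps}$, where $C,\eps>0$ are universal. The inequality also improves the exponent $1/2$ in the Aizenman--Kesten--Newman two-arm bound, makes the Chayes--Chayes--Fisher--Spencer bound on threshold widths strict, and shows that connection events are noise sensitive if and only if their largest influence tends to zero.
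\end{abstract}

\noindent\textbf{Key words:} Random connection model, component count, cluster density, percolation, pivotal site, two-arm event, noise sensitivity

\noindent\textbf{MSC 2020 subject classifications:} 60K35, 60D05, 05C80, 60G55

\section{Introduction}\label{secintro}

The number of components is one of the basic statistics of a random graph. In percolation theory its density has the role that the free energy has in statistical mechanics, so that its smoothness determines the order of the phase transition. Sykes and Essam \cite{SE} based their computation of critical probabilities on the hypothesis that this function has a single singularity. That singularity is expected to be weak: at the critical point there should be two derivatives, but not three; see \cite[Chapters 4 and 9]{Grimmett}. We prove the first half of this prediction, with no restriction on the dimension or on the range of the connections.

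Our main model is the \emph{random connection model} (RCM) $\Gamma_t$. Its vertices form a Poisson process with intensity measure $t\lambda$, where $t>0$ and $\lambda$ is a diffuse $\sigma$-finite measure on a Borel space $\bX$. Given the vertices, each pair $x,y$ is joined independently with probability $\varphi(x,y)$, for a symmetric measurable $\varphi\colon\bX^2\to[0,1]$. The RCM is \emph{stationary} if $\bX=\R^d\times\bM$, the measure $\lambda$ is the product of Lebesgue measure and a mark distribution $\BQ$, and $\varphi$ is invariant under joint translations of the two spatial arguments. This covers the Gilbert graph, Boolean models with arbitrary grains and continuum scale-free percolation.

For the unmarked model, Penrose \cite{Penrose91} proved a law of large numbers for the total number of finite components. Last, Nestmann and Schulte \cite{LNS} determined the asymptotic variance and proved a central limit theorem at every fixed intensity. Their paper is our starting point, and our question is how the component count depends on the intensity.

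We first state our results for the stationary RCM. Add to $\Gamma_t$ a vertex $o$ at the origin, with an independent mark of distribution $\BQ$ and with edges drawn according to $\varphi$. If $C_o$ denotes its component, the \emph{cluster density} is
\[
\kappa(t):=t\,\BE\,|C_o|^{-1},\qquad t>0,
\]
where $1/\infty:=0$. We call a constant \emph{universal} if it depends on nothing at all.

\begin{theorem}\label{t1.1}
There is a universal $\theta>0$ with the following property. The cluster density of every stationary RCM is twice continuously differentiable on $(0,\infty)$, and for each compact interval $J\subset(0,\infty)$,
\[
|\kappa''(t)-\kappa''(s)|\le C_J|t-s|^\theta,\qquad s,t\in J,
\]
where $C_J$ depends only on $J$.
\end{theorem}

The same regularity holds for site, bond and long-range percolation on $\Z^d$; see Corollary \ref{clattice}. If the specific heat exponent $\alpha$ is defined by $|\kappa'''(t)|\approx|t-t_c|^{-1-\alpha}$, then the theorem gives $\alpha\le-\theta<0$ whenever $\alpha$ exists.

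One continuous derivative was obtained for lattice models by Aizenman, Kesten and Newman \cite{AKN}, in their proof of the uniqueness of the infinite cluster, and for the RCM by Chebunin and Last \cite{CL}. Kesten \cite{Kesten} obtained two derivatives for bond percolation on the square lattice, using power law bounds on cluster sizes. In 2026 the absence of an infinite critical cluster on $\Z^d$ was established through the reduction of Kozma and Nitzan \cite{KN}; see \cite{Gouere} and the references there. A polynomial one-arm bound for $d\ge3$ has since been announced in \cite{OneArm}. It supplies, for that model, the kind of input that Kesten's approach needs. We use none of these results, and we need no bound on cluster sizes. In particular, our results cover the one-dimensional long-range models that do have an infinite cluster at the critical point \cite{AN}.

The estimate behind Theorem \ref{t1.1} says that a vertex rarely joins two large components.

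\begin{theorem}\label{t1.2}
There are universal $C,\eps>0$ such that, for every stationary RCM, $t>0$ and $n\in\N$,
\[
\BP\big(o\text{ has neighbours in two distinct components of }\Gamma_t\text{ of order at least }n\big)\le Cn^{-1/2-\eps}.
\]
Infinite components are allowed here.
\end{theorem}

The method of \cite{AKN} gives the exponent $1/2$. In this form, with components measured by volume, the bound is Hutchcroft's two-ghost inequality for unimodular transitive graphs \cite{H20}. Hutchcroft \cite{H21} improved the exponent under the hypothesis of a power law bound on cluster sizes. For arms measured by distance in $\Z^d$, Cerf \cite{Cerf} obtained an improvement depending on $d$. To our knowledge, no unconditional improvement for general models was known.

The next theorem needs neither stationarity nor a geometry. For measurable $A,B\subset\bX$ we write $A\leftrightarrow B$ if a vertex in $A$ and a vertex in $B$ belong to the same component.

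\begin{theorem}\label{t1.3}
There are universal $C,\eps>0$ such that every RCM with $\lambda(\bX)<\infty$ satisfies
\[
t\,\frac{d}{dt}\BP(A\leftrightarrow B\text{ in }\Gamma_t)\le C\,(t\lambda(\bX))^{1/2-\eps}
\]
for all $t>0$ and all measurable $A,B\subset\bX$.
\end{theorem}

With $\eps=0$ this is the bound of Chayes, Chayes, Fisher and Spencer \cite{CCFS}. It holds for all events and is attained by the event that the number of vertices exceeds its mean. By Theorem \ref{t1.3}, a crossing threshold in a cube of side $L$ in $\R^d$, located at an intensity of order one, has width at least of order $L^{-d/2+\eps d}$. Thus the inequality $\nu\ge2/d$ for the finite-size scaling exponent is always strict for percolation.

Our last result concerns Bernoulli percolation with parameter $p$ on a finite graph. The \emph{influence} $\Inf_v(f)$ of a site or bond $v$ on an indicator function $f$ is the probability that changing the state of $v$ changes $f$. Let $\omega^s$ arise from the configuration $\omega$ by resampling each variable independently with probability $s$. A sequence $(f_n)$ is \emph{noise sensitive} if $\Cov(f_n(\omega),f_n(\omega^s))\to0$ for every $s\in(0,1)$.

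\begin{theorem}\label{t1.4}
For $n\in\N$ consider site or bond percolation on an arbitrary finite graph, with parameter $p_n$ bounded away from $0$ and $1$. Let $f_n$ be the indicator that two given sets of vertices are joined by an open path. Then $(f_n)$ is noise sensitive if and only if $\max_v\Inf_v(f_n)\to0$.
\end{theorem}

Noise sensitivity of planar crossings was proved by Benjamini, Kalai and Schramm \cite{BKS} and quantified by Schramm and Steif \cite{SS}. Both proofs use that the crossing can be decided by inspecting few sites. The majority function shows that Theorem \ref{t1.4} fails for general increasing events.

All four theorems follow from one inequality for finite graphs, Theorem \ref{tmain}. Here is the idea. Give the $m$ sites independent birth times, and reveal the graph until a time $\delta$ before the end. If $\delta$ is somewhat smaller than $r^{-1/2}$, a site that is pivotal at the end is likely to lie between two components of order $r$ already. We keep only such sites and condition on all others. This gives a problem of the same kind, of effective size about $\delta r^{-1/2}m$ by \cite{AKN}, whose number of pivotal sites has to be multiplied by $1/\delta$. So far this at best reproduces the bound $\sqrt m$. However, components of different orders are disjoint. Among many dyadic scales $r$ there is therefore one whose components contain only a small fraction of the sites. At that scale we gain a factor $2$, and iteration gives a power.

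The change of parameter for a single component is taken from \cite{AKN,Newman}, and its complex version from \cite{Kesten}. Marking sites by a ghost field in two-arm estimates follows \cite{H20}. Conditioning on the graph shortly before the final time is used for variance bounds in \cite{LNS}. The recursion resembles the shrinkage of Boolean formulae under random restrictions \cite{HRY}; for series-parallel networks, a bound like that in Theorem \ref{t1.3} is due to Boppana \cite{Boppana}. Our value of $\eps$ is extremely small, and we prove nothing about the failure of the third derivative in a stationary model.

Section \ref{secpre} introduces networks. Section \ref{secchange} finds a scale with few two-arm sites, and Section \ref{secyoung} controls the dependence of connections on recently born sites. The general inequality is proved in Section \ref{secpiv}. Theorems \ref{t1.1} and \ref{t1.2} are deduced in Section \ref{sectotal}, and Theorems \ref{t1.3} and \ref{t1.4} in Section \ref{secconn}.

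\section{Preliminaries}\label{secpre}

The letter $c$ denotes positive universal constants that may change from line to line.

A \emph{network} consists of a finite graph $H$, a set $V$ of vertices of $H$ called \emph{sites}, rates $\mu_v>0$ for $v\in V$, and a set $T$ of vertices outside $V$ called \emph{terminals}. All vertices outside $V$ are called \emph{permanent}. We write
\[
m:=\sum_{v\in V}\mu_v,\qquad N:=|T|.
\]
The sites have independent birth times $\tau_v$, exponentially distributed with rates $\mu_v$. A site is \emph{open} at time $t$ if $\tau_v\le t$, and \emph{closed} otherwise. Let $H_t$ be the subgraph induced by the permanent vertices and the sites open at time $t$.

For $v\in V$ let $n_v(t)$ be the number of components of $H_t-v$ that contain both a terminal and a neighbour of $v$. It is independent of $\tau_v$. We call $v$ \emph{pivotal} if $n_v(1)\ge2$, and we set
\[
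\Pi:=\sum_{v\in V}\mu_v\,\BP(\tau_v>1,\ n_v(1)\ge2).
\]

Networks are related to the RCM by the thinning theorem for Poisson processes \cite[Chapter 5]{LP}. Suppose that $\lambda(\bX)<\infty$ and $0<t<b$. Take $H:=\Gamma_b$ and let all its vertices be sites of rate one. Then
\begin{equation}\label{ethin}
\Gamma_t\overset{d}{=}H_{u(t)},\qquad u(t):=-\log(1-t/b),\qquad \BE m=b\lambda(\bX).
\end{equation}
Note that $u(t)=1$ if $b=t/(1-e^{-1})$.

Given a network and $h\in(0,1]$, we \emph{mark} each site with probability $h$, independently of everything else. Terminals and marked sites are called \emph{green}, and so is every component containing a green vertex. Let $g_v(t)$ be the number of green components of $H_t-v$ containing a neighbour of $v$. Define
\[
a_h(t):=\sum_{v\in V}\mu_v\,\BE\big[\I\{\tau_v>t\}(g_v(t)-1)_+\big],
\]
and let $G_h(t)$ be the expected number of green components of $H_t$. A closed site $v$ is born at rate $\mu_v$, and its birth changes the number of green components by
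$\I\{g_v(t)=0,\ v\text{ is marked}\}-(g_v(t)-1)_+$. Hence
\begin{equation}\label{erusso}
|G_h'(t)+a_h(t)|\le hm.
\end{equation}

For disjoint $A,B\subset V$, the probability that at time $t$ all sites of $A$ are open and all sites of $B$ are closed is
\[
P_t(A,B):=\prod_{v\in A}(1-e^{-t\mu_v})\prod_{v\in B}e^{-t\mu_v}.
\]
This is an entire function of $t$. Let $\cC$ be the family of non-empty connected vertex sets $C$ of $H$ whose outer vertex boundary $\partial C$ consists of sites. For $C\in\cC$ put $\|C\|:=|C\cap V|$ and $P_t(C):=P_t(C\cap V,\partial C)$. The latter is the probability that $C$ is a component of $H_t$. Therefore
\begin{equation}\label{eG}
G_h(t)=\sum_{C\in\cC}f_h(C)P_t(C),
\end{equation}
where $f_h(C):=1$ if $C\cap T\ne\emptyset$ and $f_h(C):=1-(1-h)^{\|C\|}$ otherwise.

For $l\in\N_0$ let $\cC_l:=\{C\in\cC:2^l\le\|C\|<2^{l+1}\}$ and $\nu_l(t):=\sum_{C\in\cC_l}P_t(C)$. Components are disjoint and the expected number of open sites is at most $tm$, so
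\begin{equation}\label{emass}
\sum_{l\ge0}2^l\nu_l(t)\le tm.
\end{equation}
Finally, we fix the scales
\[
h_j:=2^{-j},\qquad \delta_j:=\tfrac1{16}\sqrt{h_j/j},\qquad j\in\N.
\]

\section{Change of intensity}\label{secchange}

The argument of \cite{AKN} bounds $a_h$ by a multiple of $\sqrt h\,m$ when there are few terminals. In this section we show that at some scale from a bounded range the bound is considerably better.

\begin{proposition}\label{pscale}
For all $\gamma>0$ and $j_0\in\N$ there is a $j_1\ge j_0$ with the following property. For every network with $m>0$ and $4^{j_1}N\le m$ there is a $j\in\{j_0,\dots,j_1\}$ such that
\[
a_{h_j}(s)\le\gamma\delta_jm,\qquad s\in[1-\delta_j,1].
\]
\end{proposition}

The proof needs two lemmas.

\begin{lemma}\label{lchange}
Let $A,B\subset V$ be disjoint with $|A|\le L$, and write $P_t:=P_t(A,B)$.
\begin{itemize}
\item[(a)] For $t\ge1/2$ and $y\in\R$ we have $|P_{t+\mathrm{i}y}|\le e^{2Ly^2}P_t$.
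\item[(b)] Let $q>1$ and $t_1:=t_0+q(t-t_0)$. If $t_0,t_1\ge1/2$, then
\[
P_t\le e^{2Lq(t-t_0)^2}P_{t_0}^{1-1/q}P_{t_1}^{1/q}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $\mu>0$ and $t\ge1/2$,
\[
\frac{\mu^2e^{-\mu t}}{(1-e^{-\mu t})^2}=\frac{\mu^2}{4\sinh^2(\mu t/2)}\le t^{-2}\le4.
\]
Part (a) follows because
\[
|1-e^{-\mu(t+\mathrm{i}y)}|^2=(1-e^{-\mu t})^2+2e^{-\mu t}(1-\cos\mu y)\le(1-e^{-\mu t})^2(1+4y^2).
\]
The first display also shows that $(\log P_t)''\ge-4L$. So $\log P_t+2Lt^2$ is convex on $[1/2,\infty)$. Since $t=(1-1/q)t_0+t_1/q$, this gives (b), even with $q-1$ in place of $q$ in the exponential.
\end{proof}

\begin{lemma}\label{lcauchy}
Let $L\ge1$ and let $\mathcal A\subset\cC$ consist of sets with $\|C\|\le L$. For $s\in[3/4,5/4]$ and $r\in\{1,2,3\}$, the $r$-th derivatives in time satisfy
\begin{equation}\label{ecauchy}
\sum_{C\in\mathcal A}|P^{(r)}_s(C)|\le cL^{r/2}\max_{|t-s|\le L^{-1/2}/16}\ \sum_{C\in\mathcal A}P_t(C),
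\end{equation}
where the maximum is over real $t$. In particular,
\begin{equation}\label{ecrude}
\sum_{C\in\cC_l}|P^{(r)}_s(C)|\le c\,m\,2^{l(r/2-1)},\qquad l\in\N_0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Cauchy's formula on the circle with centre $s$ and radius $L^{-1/2}/16$, and sum the absolute values under the integral. On this circle $|P_z(C)|\le e^{1/128}P_{\operatorname{Re}z}(C)$ by Lemma \ref{lchange}(a). This proves \eqref{ecauchy}. Together with \eqref{emass} it gives \eqref{ecrude}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pscale}]
Let $J\ge j_0$ be an integer, to be chosen depending only on $\gamma$ and $j_0$, and put $j_1:=2J$. The numbers $\pi_l:=2^l\nu_l(1)/m$ have sum at most one by \eqref{emass}. Since $\sum_{k\in\Z}2^{-|k|/2}\le6$, there is a $j\in\{J,\dots,2J\}$ with
\[
\sum_{l\ge0}2^{-|l-j|/2}\pi_l\le 6/J\le12/j.
\]
By H\"older's inequality,
\begin{equation}\label{epigeon}
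\sum_{l\ge0}2^{-|l-j|/2}\pi_l^{3/4}\le cj^{-3/4}.
\end{equation}
Write $h:=h_j$ and $\delta:=\delta_j$, and let $s\in[1-\delta,1]$.

Let $L:=2^{l+1}$ and $|t-s|\le L^{-1/2}/16$. Then $|t-1|\le1/8$, so that $t_1:=1+4(t-1)$ lies in $[1/2,3/2]$. Also $8L(t-1)^2\le32\delta^22^l+1$. Lemma \ref{lchange}(b) with $q=4$, H\"older's inequality and \eqref{emass} yield
\[
\nu_l(t)\le e^{32\delta^22^l+1}\nu_l(1)^{3/4}\nu_l(t_1)^{1/4}\le c\,m\,2^{-l}e^{32\delta^22^l}\pi_l^{3/4}.
\]
Hence Lemma \ref{lcauchy} gives
\begin{equation}\label{efine}
\sum_{C\in\cC_l}|P_s'(C)|\le c\,m\,2^{-l/2}\min\big\{1,e^{32\delta^22^l}\pi_l^{3/4}\big\}.
\end{equation}

We differentiate \eqref{eG} and use
\[
f_h(C)\le\min\{1,h\|C\|\}+\I\{C\cap T\ne\emptyset,\ \|C\|\le1/h\}.
\]
At any time at most $N$ components contain a terminal. By \eqref{ecauchy} the indicator therefore contributes at most $cNh^{-1/2}\le chm$, because $N\le h^2m$. Moreover, $\min\{1,h2^l\}2^{-l/2}=\sqrt h\,2^{-|l-j|/2}$. From \eqref{erusso} and \eqref{efine} we obtain
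\[
\frac{a_h(s)}m\le ch+c\sqrt h\sum_{l\ge0}2^{-|l-j|/2}\min\big\{1,e^{32\delta^22^l}\pi_l^{3/4}\big\}.
\]
Let $R\ge1$. For the terms with $\delta^22^l\le R^2$ we use \eqref{epigeon}. The others contribute at most $c\sum_{2^l>R^2/\delta^2}2^{-l/2}\le c\delta/R$. As $\sqrt h=16\delta\sqrt j$, it follows that
\[
\frac{a_h(s)}{\delta m}\le c\Big(\sqrt{j2^{-j}}+e^{32R^2}j^{-1/4}+\frac1R\Big).
\]
This is at most $\gamma$ if we choose first $R$ and then $J$ large enough.
\end{proof}

\section{Paths through young sites}\label{secyoung}

In this section we fix $j\in\N$ and write $h:=h_j$ and $\delta:=\delta_j$. A site is \emph{young} if it is born after time $1-\delta$. The \emph{cost} of a path is the number of young sites on it, endpoints included. Paths consisting of one vertex are allowed.

Let $s\in[1-\delta,1]$ and let $v$ be closed at time $s$. The \emph{depth} of a green component of $H_s$ adjacent to $v$ is the least cost of a path in this component from a neighbour of $v$ to a green vertex. Let $D_v(s)$ be the second smallest of these $g_v(s)$ depths, counted with multiplicity. We put $D_v(s):=\infty$ if $g_v(s)<2$.

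\begin{proposition}\label{pdepth}
For every network, $s\in[1-\delta,1]$ and $k\in\N_0$,
\[
M_k(s):=\sum_{v\in V}\mu_v\BP(\tau_v>s,\ D_v(s)=k)\le2(3/4)^ka_h(s)+\rho_k\,(m+a_h(s)),
\]
where $\rho_k:=2h^6e^{-hk/2}$.
\end{proposition}

We first treat a single connection. For a set $U$ of vertices of $H$ let $w(t)$ be the probability that $U$ meets a green component of $H_t$.

\begin{lemma}\label{lcompare}
If $s\in[1-\delta,1]$ and $w(s)\ge h^{12}$, then $w(1-\delta)\ge w(s)/4$.
\end{lemma}

\begin{proof}
For $L\in\N$ let $w_L(t)$ be the probability that the union of the components of $H_t$ meeting $U$ contains a terminal or at least $L$ sites. To decide this event, explore the components by inspecting one site at a time, according to a rule that does not depend on $t$. Stop when a terminal is reached, when $L$ open sites have been found, or when nothing is left to explore. The possible outcomes partition the configurations into cylinder events, with probabilities $P_t(A,B)$ where $|A|\le L$.

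Let $q:=12j+1$, so that $2q\delta^2\le h/9$. We apply Lemma \ref{lchange}(b) with $t_0=1-\delta$ to the successful outcomes and sum using H\"older's inequality. This gives
\[
w_L(s)\le e^{hL/9}\,w_L(1-\delta)^{1-1/q}.
\]
Now let $L$ be random with $\BP(L=n)=h(1-h)^{n-1}$, $n\in\N$. Then $w(t)=\BE w_L(t)$. Since $e^{h/9}\le1+h/8$, we have $\BE e^{hL/9}\le9/7$. The factor $e^{hL/9}$ increases with $L$ and $w_L(1-\delta)$ decreases, so the two factors are negatively correlated. With Jensen's inequality we obtain
$w(s)\le\frac97w(1-\delta)^{1-1/q}$. Consequently
\[
w(1-\delta)\ge(7/9)^2\,w(s)\,w(s)^{1/(12j)}\ge w(s)/4,
\]
because $w(s)^{1/(12j)}\ge h^{1/j}=1/2$.
\end{proof}

\begin{lemma}\label{ldepth}
Let $s\in[1-\delta,1]$ and let $D$ be the least cost of a path in $H_s$ from $U$ to a green vertex, with $D:=\infty$ if there is none. Then
\[
\BP(k\le D<\infty)\le(3/4)^k\,\BP(D<\infty)+\rho_k,\qquad k\in\N_0.
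\]
\end{lemma}

\begin{proof}
We first show
\begin{equation}\label{edepth1}
\BP(k\le D<\infty)\le(3/4)^k\,\BP(D<\infty)+h^{12}
\end{equation}
by induction on $k$, simultaneously for all networks and all $U$. The case $k=0$ is trivial. In the induction step we may assume that $\BP(D<\infty)=w(s)\ge h^{12}$. Since $\BP(D=0)=w(1-\delta)$, Lemma \ref{lcompare} gives
\begin{equation}\label{econtract}
\BP(0<D<\infty)\le\tfrac34\BP(D<\infty).
\end{equation}

Let $R$ be the union of the components of $H_{1-\delta}$ meeting $U$. Let $S$ be the set of vertices outside $R$ that belong to $U$ or have a neighbour in $R$. All of them are sites closed at time $1-\delta$. Let $U'\subset S$ consist of those born by time $s$. We condition on $R$, $U'$ and the marks in $R\cup U'$. This does not affect the birth times and marks of the sites outside $R\cup S$.

Form a new network by deleting $R$ and $S\setminus U'$, making the vertices of $U'$ permanent, and adding the marked ones among them to the terminals. Let $D'$ be the analogue of $D$ for the set $U'$ in this network. Suppose that $D>0$, which means that $R$ contains no green vertex. Then every path in $H_s$ from $U$ to a green vertex visits $U'$, and it stays outside $R$ after its last visit. Conversely, every vertex of $U'$ can be reached from $U$ at cost one. Hence $D=1+D'$. The induction hypothesis for the new network yields
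\[
\BP(k+1\le D<\infty)\le(3/4)^k\,\BP(0<D<\infty)+h^{12},
\]
and \eqref{econtract} completes the induction.

Next let $k\ge1$ and condition on all birth times. If $k\le D<\infty$, then for each $i\in\{1,\dots,k-1\}$ there is a young site whose least cost from $U$ equals $i$. Whenever such sites exist, we can select one for each $i$ without looking at the marks. On $\{D\ge k\}$ all selected sites are unmarked. Thus
\[
\BP(k\le D<\infty)\le(1-h)^{k-1},
\]
which is also true for $k=0$. The lemma follows from this and \eqref{edepth1}, since
$\min\{h^{12},(1-h)^{k-1}\}\le h^6(1-h)^{(k-1)/2}\le\rho_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pdepth}]
Fix $v\in V$. For $C\in\cC$ with $v\in\partial C$, delete $C\cup\partial C$ from the network. Let $D^C$ be the variable of Lemma \ref{ldepth} for what remains, with $U$ the set of remaining neighbours of $v$. It is independent of the event that $C$ is a green component of $H_s$. That event has probability $f_h(C)P_s(C)$ and implies $\tau_v>s$.

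If $\tau_v>s$ and $D_v(s)=k$, then $D^C=k$ for an adjacent green component $C$ of smallest depth. By Lemma \ref{ldepth},
\begin{align*}
\BP(\tau_v>s,\ D_v(s)=k)&\le\sum_{C\in\cC:\,v\in\partial C}f_h(C)P_s(C)\big[(3/4)^k\BP(D^C<\infty)+\rho_k\big]\\
&=\BE\Big[\I\{\tau_v>s\}\big((3/4)^kg_v(s)\I\{g_v(s)\ge2\}+\rho_kg_v(s)\big)\Big].
\end{align*}
For $g\in\N_0$ we have $g\I\{g\ge2\}\le2(g-1)_+$ and $g\le1+(g-1)_+$. It remains to multiply by $\mu_v$ and to sum over $v$.
\end{proof}

\section{Pivotal sites}\label{secpiv}

We now come to the general inequality. It makes no assumption on the graph, its degrees or the rates.

\begin{theorem}\label{tmain}
There are universal constants $C_0<\infty$ and $\eps\in(0,1/4]$ such that every network satisfies
\[
\Pi\le C_0\,N^{1/2+\eps}m^{1/2-\eps}.
\]
\end{theorem}

The following lemma shows that a pivotal site is likely to be recognizable as a candidate before time one. With the notation of Section \ref{secyoung}, put
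\[
x_k:=\frac{\delta}{2(k+1)^3},\qquad s_k:=1-x_k,\qquad k\in\N_0.
\]

\begin{lemma}\label{lcover}
For $v\in V$ let $E_v:=\{\tau_v>1,\ n_v(1)\ge2\}$. Then
\[
\BP(E_v)\le2\sum_{k\ge0}\BP\big(E_v\cap\{D_v(s_k)=k\}\big).
\]
\end{lemma}

\begin{proof}
On $E_v$ we have $D_v(1)<\infty$, because terminals are green. Almost surely $H_{s_k}=H_1$ for large $k$. So there is a smallest $k$ with $D_v(s_k)\le k$. For this $k$ either $D_v(s_k)=k$, or $k\ge1$ and the event
\[
B_k:=\{D_v(s_k)\le k-1<D_v(s_{k-1})\}
\]
occurs. It suffices to show that $\sum_{k\ge1}\BP(E_v\cap B_k)\le\BP(E_v)/2$.

Condition on the marks and on $H_{1-\delta}$, $H_{s_k}$ and $H_1$, and suppose that $E_v$ occurs and $D_v(s_k)\le k-1$. Choose two paths of cost at most $k-1$ from neighbours of $v$ to green vertices, lying in distinct components of $H_{s_k}$. If both paths are present at time $s_{k-1}$, then they lie in distinct components at that time too, and $B_k$ fails. The birth time of a young site on these paths has a decreasing conditional density on $(1-\delta,s_k]$. It thus exceeds $s_{k-1}$ with probability at most
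\[
\frac{x_{k-1}-x_k}{\delta-x_k}\le\frac{x_{k-1}}\delta=\frac1{2k^3}.
\]
There are at most $2(k-1)$ such sites, and $\sum_{k\ge1}(k-1)/k^3=\zeta(2)-\zeta(3)<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
We begin by fixing the constants. For $j\in\N$, $\gamma\in(0,1]$ and $\eps\in[0,1/4]$ define
\[
\Sigma_j(\eps):=2\sum_{k\ge0}\frac1{x_k}\Big[2x_k\big((3/4)^k\gamma\delta+\rho_k\big)\Big]^{1/2-\eps},
\]
where $h$, $\delta$, $x_k$ and $\rho_k$ belong to the index $j$. Inserting their values, we find
\begin{align*}
\Sigma_j(0)&\le c\sqrt\gamma\sum_{k\ge0}(k+1)^{3/2}(3/4)^{k/2}+c\,h^3\delta^{-1/2}\sum_{k\ge0}(k+1)^{3/2}e^{-hk/4}\\
&\le c\sqrt\gamma+c\,(j2^{-j})^{1/4}.
\end{align*}
Choose $\gamma$ and $j_0$ such that $\Sigma_j(0)\le1/4$ for all $j\ge j_0$. Let $j_1$ be given by Proposition \ref{pscale}. Each $\Sigma_j$ is continuous on $[0,1/4]$ by dominated convergence. We can therefore fix $\eps\in(0,1/4]$ with
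\begin{equation}\label{eSigma}
\Sigma_j(\eps)\le1/2,\qquad j_0\le j\le j_1.
\end{equation}
Put $C_0:=4^{j_1}$. None of these choices depends on a network.

If $N=0$ or $m=0$, then $\Pi=0$. For $n\in\N$ let $\Lambda_n$ be the supremum of $\Pi/(N^{1/2+\eps}m^{1/2-\eps})$ over all other networks with at most $n$ sites. It is finite, because $\Pi\le\sum_v\mu_ve^{-\mu_v}\le\min\{m,n\}$. We claim that
\begin{equation}\label{eLambda}
\Lambda_n\le\max\{C_0,\Lambda_n/2\}.
\end{equation}
This implies $\Lambda_n\le C_0$ and hence the theorem.

Consider a network with at most $n$ sites and $N,m>0$. If $m\le C_0N$, then $\Pi\le m\le C_0N^{1/2+\eps}m^{1/2-\eps}$. Otherwise let $j$ be the index from Proposition \ref{pscale}. Since $a_h(s)\le\gamma\delta m\le m$ on $[1-\delta,1]$, Proposition \ref{pdepth} gives
\begin{equation}\label{eMk}
M_k(s_k)\le2m\big((3/4)^k\gamma\delta+\rho_k\big),\qquad k\in\N_0.
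\end{equation}

Fix $k$ and let $V_k:=\{v\in V:\tau_v>s_k,\ D_v(s_k)=k\}$. This set is determined by $H_{s_k}$ and the marks. Condition on these, and also on the states at time one of all sites outside $V_k$. The sites $v\in V_k$ are then open at time one independently, with probabilities $1-e^{-x_k\mu_v}$. So the conditional law of $H_1$ is that of the graph at time one in a new network. In it, the open sites outside $V_k$ are permanent, the closed ones are deleted, and $v\in V_k$ has rate $x_k\mu_v$. Its terminals are the original $N$ terminals; the marks play no further role.

The new network has at most $n$ sites, and a site of $V_k$ is pivotal in it exactly if it is pivotal in the original network. Its total rate $m_k:=x_k\sum_{v\in V_k}\mu_v$ has expectation $x_kM_k(s_k)$. By the definition of $\Lambda_n$ and Jensen's inequality,
\[
x_k\sum_{v\in V}\mu_v\BP\big(E_v\cap\{D_v(s_k)=k\}\big)\le\Lambda_nN^{1/2+\eps}\,\BE m_k^{1/2-\eps}\le\Lambda_nN^{1/2+\eps}\big(x_kM_k(s_k)\big)^{1/2-\eps}.
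\]
We divide by $x_k$ and sum over $k$. Lemma \ref{lcover}, \eqref{eMk} and \eqref{eSigma} show that
\[
\Pi\le\Lambda_n\Sigma_j(\eps)N^{1/2+\eps}m^{1/2-\eps}\le\tfrac12\Lambda_nN^{1/2+\eps}m^{1/2-\eps}.
\]
This proves \eqref{eLambda}.
\end{proof}

From now on $C_0$ and $\eps$ are the constants of Theorem \ref{tmain}. Pivotal sites can also be counted with multiplicity.

\begin{corollary}\label{cmult}
Every network satisfies
\[
\sum_{v\in V}\mu_v\BE\big[\I\{\tau_v>1\}(n_v(1)-1)_+\big]\le C_0N^{1/2+\eps}m^{1/2-\eps}+N.
\]
\end{corollary}

\begin{proof}
As $n_v(1)$ is independent of $\tau_v$ and $\mu e^{-\mu}\le1-e^{-\mu}$, the left-hand side is at most
\[
\Pi+\BE\sum_{v\in V}\I\{\tau_v\le1\}(n_v(1)-2)_+.
\]
In each component of $H_1$ containing terminals, choose a minimal subtree containing all of them. The leaves of the resulting forest are terminals. An open site with $n_v(1)\ge2$ belongs to the forest and has degree at least $n_v(1)$ there. In a forest the sum of $(\deg-2)_+$ over all vertices is at most the number of leaves. So the last sum is at most $N$.
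\end{proof}

\section{Total number of components}\label{sectotal}

Put $\theta:=\eps/(1+\eps)$. For a compact interval $J$ and a twice differentiable function $F$ let
\[
\|F\|_J:=\sup_J\big(|F|+|F'|+|F''|\big)+\sup_{s,t\in J,\,s\ne t}\frac{|F''(t)-F''(s)|}{|t-s|^\theta}.
\]
We write $K(G)$ for the number of components of a finite graph $G$. Theorem \ref{t1.1} will follow from a bound that is uniform over all finite models.

\begin{theorem}\label{tfinite}
For each compact interval $J\subset(0,\infty)$ there is a constant $C_J$, depending only on $J$, such that the following holds.
\begin{itemize}
\item[(a)] Every network without permanent vertices satisfies $\|t\mapsto\BE K(H_t)\|_J\le C_Jm$.
\item[(b)] Every RCM with $\lambda(\bX)<\infty$ satisfies $\|t\mapsto\BE K(\Gamma_t)\|_J\le C_J\lambda(\bX)$.
\end{itemize}
\end{theorem}

There is no such uniform modulus of continuity for the third derivative. Indeed, take $\lambda(\bX)=n$ and $\varphi\equiv1/n$. By \cite{ER}, $\BE K(\Gamma_t)/n$ tends to $y-y^2/2$, where $y\in(0,1]$ solves $ye^{-y}=te^{-t}$. The third derivative of this limit jumps at $t=1$.

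We first bound $a_h$ at every scale.

\begin{lemma}\label{lghost}
For every network without terminals, $t>0$ and $h\in(0,1/2]$,
\[
a_h(t)\le c\,m\,h^{1/2+\eps}.
\]
\end{lemma}

\begin{proof}
The mark of $v$ is independent of $(\tau_v,g_v(t))$. Hence
\[
t(1-h)a_h(t)=\BE\sum_{v\text{ unmarked}}t\mu_v\I\{\tau_v>t\}(g_v(t)-1)_+.
\]
Condition on the marks and on the states of the marked sites at time $t$. Turn the open marked sites into terminals, delete the closed marked sites, and give each unmarked site $v$ the rate $t\mu_v$. The variable $n_v(1)$ of the new network corresponds to $g_v(t)$. The total rate is at most $tm$, and the expected number of terminals is at most $htm$. By Corollary \ref{cmult} and Jensen's inequality, the last display is at most $C_0tmh^{1/2+\eps}+htm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tfinite}]
(a) Multiplying all rates by a constant rescales time. By a covering argument it is thus enough to treat $J=[3/4,5/4]$. For $j\in\N_0$ write $h=2^{-j}$ and define
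\[
F_j(t):=G_h(t)-G_{h/2}(t)=\sum_{C\in\cC}\big[(1-h/2)^{\|C\|}-(1-h)^{\|C\|}\big]P_t(C).
\]
Since $G_1(t)=\BE K(H_t)\le tm$ and $G_h(t)\to0$ as $h\to0$, we have $\BE K(H_t)=\sum_{j\ge0}F_j(t)$.

For $\|C\|=n$ the bracket lies between $0$ and $hne^{-hn/2}$. By \eqref{ecrude},
\begin{equation}\label{eFj}
\sup_J|F_j^{(r)}|\le c\,m\sum_{l\ge0}h2^{lr/2}e^{-h2^{l-1}}\le c\,m\,h^{1-r/2},\qquad r\in\{1,2,3\}.
\end{equation}
For the first derivative we have the better bound
\[
\sup_J|F_j'|\le c\,m\,h^{1/2+\eps}.
\]
It follows from \eqref{erusso} and Lemma \ref{lghost} if $j\ge1$, and from \eqref{eFj} if $j=0$.

Let $y:=h^{(1+\eps)/2}/4$. For $t\in J$ at least one of $t\pm y$ belongs to $J$. Taylor's formula for $F_j'$ gives
\[
|F_j''(t)|\le\frac2y\sup_J|F_j'|+\frac y2\sup_J|F_j'''|\le c\,m\,h^{\eps/2}.
\]
So the series $\sum_jF_j$ can be differentiated twice term by term, and its first two derivatives are bounded by $cm$. Using \eqref{eFj} with $r=3$ once more, we obtain for $s,t\in J$ that
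\[
\sum_{j\ge0}|F_j''(t)-F_j''(s)|\le c\,m\sum_{j\ge0}\min\big\{2^{-j\eps/2},2^{j/2}|t-s|\big\}\le c\,m\,|t-s|^\theta.
\]

(b) Use \eqref{ethin} with $b:=2\max J$. The function $u$ is smooth on $J$ and maps it to a compact subinterval of $(0,\infty)$. Apply (a) conditionally on $\Gamma_b$, compose with $u$, and take expectations. The bound in (a) justifies differentiation under the expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Let $W:=[0,L]^d$ and let $\Gamma_t^W$ be the subgraph induced by the vertices in $W\times\bM$. For $x\in W$ let $C_x^W$ be the component of a vertex added to $\Gamma_t^W$ at $x$, with an independent mark. The Mecke equation (see \cite[Section 4]{LNS} for the version with edge marks) gives
\[
\BE K(\Gamma_t^W)=t\int_W\BE\,|C_x^W|^{-1}\,dx.
\]
Let $C_o^R$ be the component of $o$ among the vertices within distance $R$ of the origin. If $x$ has distance at least $R$ from $\partial W$, then by stationarity the integrand lies between $\BE|C_o|^{-1}$ and $\BE|C_o^R|^{-1}$. Since $|C_o^R|\uparrow|C_o|$ as $R\to\infty$, we conclude that $L^{-d}\BE K(\Gamma_t^W)\to\kappa(t)$ as $L\to\infty$. By Theorem \ref{tfinite}(b) these functions have norm $\|\cdot\|_J$ at most $C_J$. The Arzel\`a--Ascoli theorem shows that $\kappa$ is twice continuously differentiable and $\|\kappa\|_J\le C_J$.
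\end{proof}

On a lattice, the cluster density is the expected reciprocal size of the open cluster of the origin. In site percolation a closed origin contributes zero.

\begin{corollary}\label{clattice}
Let $d\in\N$. In the following models on $\Z^d$ the cluster density has a locally $\theta$-H\"older continuous second derivative:
\begin{itemize}
\item[(a)] site or bond percolation, as a function of $p\in(0,1)$;
\item[(b)] long-range percolation with edge probabilities $1-e^{-t\psi(x-y)}$, where $\psi\ge0$ is symmetric and summable, as a function of $t\in(0,\infty)$.
\end{itemize}
\end{corollary}

\begin{proof}
For site percolation apply Theorem \ref{tfinite}(a) to boxes, with unit rates and $p=1-e^{-t}$, and pass to the limit as in the preceding proof. Bond percolation is a special case of (b). For (b), take as sites the pairs $\{x,y\}$ of distinct points of a box with $\psi(x-y)>0$. Give them the rates $\psi(x-y)$, and let two pairs be adjacent if they intersect. The components of $H_t$ correspond to the clusters in the box with at least two vertices. The same limit argument applies to their density. The density $\exp(-t\sum_{x\ne0}\psi(x))$ of isolated vertices is smooth.
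\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
For a finite graph $G$ let $Z_n(G)$ count the vertices $v$ having neighbours in two distinct components of $G-v$ of order at least $n$. Consider a network in which all vertices are sites of rate one, and put $h:=1/(n+1)$. Given the birth times, distinct components of order at least $n$ are green independently, each with probability at least $1/2$. Furthermore, $H_1-v$ is independent of $\tau_v$, and $\BP(\tau_v\le1)=(e-1)\BP(\tau_v>1)$. Lemma \ref{lghost} therefore gives
\[
\BE Z_n(H_1)\le4(e-1)a_h(1)\le c\,m\,n^{-1/2-\eps}.
\]
By \eqref{ethin} with $u(t)=1$ we get $\BE Z_n(\Gamma_t^W)\le c\,tL^dn^{-1/2-\eps}$ for $W=[0,L]^d$.

Let $p_R$ be the probability that two distinct components of $\Gamma_t$ each contain a connected set of $n$ vertices that includes a neighbour of $o$ and lies within distance $R$ of the origin. As $R\to\infty$, $p_R$ increases to the probability in the theorem. Vertices in distinct components of $\Gamma_t$ are not connected in $\Gamma_t^W$. Hence the Mecke equation yields
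\[
t(L-2R)^dp_R\le\BE Z_n(\Gamma_t^W),\qquad L>2R.
\]
Let first $L\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Connection events}\label{secconn}

In this last section we use Theorem \ref{tmain} with two terminals. Given a network without terminals and vertex sets $A$ and $B$, add one terminal adjacent to all of $A$ and another adjacent to all of $B$. The terminals are connected in the enlarged graph at time $u$ exactly if $A\leftrightarrow B$ in $H_u$. The state of $v$ at time one decides this event exactly if $n_v(1)=2$. Russo's formula and Theorem \ref{tmain} give
\begin{equation}\label{etwo}
\frac{d}{du}\Big|_{u=1}\BP(A\leftrightarrow B\text{ in }H_u)=\Pi\le2C_0\,m^{1/2-\eps}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Fix $t_0>0$ and use \eqref{ethin} with $b:=t_0/(1-e^{-1})$. Then $u(t_0)=1$ and $t_0u'(t_0)=e-1$. Given $H=\Gamma_b$, the probability of $A\leftrightarrow B$ in $H_u$ has a derivative between $0$ and $m$ for all $u$. So we may differentiate under the expectation. By \eqref{etwo} and Jensen's inequality,
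\[
t_0\,\frac{d}{dt}\Big|_{t=t_0}\BP(A\leftrightarrow B\text{ in }\Gamma_t)\le2(e-1)C_0\,\BE m^{1/2-\eps}\le c\,(t_0\lambda(\bX))^{1/2-\eps}.\qedhere
\]
\end{proof}

For Bernoulli percolation the same inequality controls the total influence of any set of variables.

\begin{proposition}\label{pinf}
Let $p_0\in(0,1/2]$. Consider site or bond percolation with $p\in[p_0,1-p_0]$ on a finite graph, and let $f:=\I\{A\leftrightarrow B\}$. Then every set $S$ of sites, respectively bonds, satisfies
\[
\sum_{v\in S}\Inf_v(f)\le C_1|S|^{1/2-\eps},
\]
where $C_1$ depends only on $p_0$.
\end{proposition}

\begin{proof}
In the bond case subdivide every edge by a site and make the original vertices permanent. In both cases condition on the variables outside $S$. This leaves a network with site set $S$ and all rates equal to $\mu:=-\log(1-p)$. Its quantity $\Pi$ is $\mu(1-p)$ times the sum of the conditional influences. Apply \eqref{etwo} with $m=\mu|S|$ and take expectations.
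\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
We use the following criterion: if $p_n$ is bounded away from $0$ and $1$ and $\sum_v\Inf_v(f_n)^2\to0$, then $(f_n)$ is noise sensitive. It is due to Benjamini, Kalai and Schramm \cite{BKS} for $p_n=1/2$, and follows for general $p_n$ from the bounds of Keller and Kindler \cite{KK}.

Let $\eta_n:=\max_v\Inf_v(f_n)$. By Proposition \ref{pinf}, the $i$-th largest influence is at most $C_1i^{-1/2-\eps}$. Thus
\[
\sum_v\Inf_v(f_n)^2\le\sum_{i\ge1}\min\big\{\eta_n^2,\ C_1^2i^{-1-2\eps}\big\},
\]
which tends to zero if $\eta_n\to0$. Conversely, $f_n$ is increasing, so its Fourier--Walsh coefficient at $\{v\}$ has modulus $\sqrt{p_n(1-p_n)}\Inf_v(f_n)$. Hence
\[
\Cov(f_n(\omega),f_n(\omega^s))\ge(1-s)p_n(1-p_n)\eta_n^2,
\]
and noise sensitivity forces $\eta_n\to0$.
\end{proof}

As an example, let $d\ge2$ and consider the event that the two ends of the cylinder $(\Z/L\Z)^{d-1}\times\{0,\dots,L\}$ are connected. For $L\ge3$ each site or bond has $L^{d-1}$ translates with the same influence, so Proposition \ref{pinf} shows that all influences tend to zero uniformly. These crossing events are therefore noise sensitive in every dimension, for every sequence of parameters bounded away from $0$ and $1$.

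\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M.~Newman (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} \textbf{111}, 505--531.

\bibitem{AN} M.~Aizenman and C.~M.~Newman (1986). Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models. \emph{Comm. Math. Phys.} \textbf{107}, 611--647.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm (1999). Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{90}, 5--43.

\bibitem{Boppana} R.~B.~Boppana (1985). Amplification of probabilistic Boolean formulas. In \emph{26th Annual Symposium on Foundations of Computer Science}, 20--29.

\bibitem{Cerf} R.~Cerf (2015). A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} \textbf{43}, 2458--2480.

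\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher and T.~Spencer (1986). Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.} \textbf{57}, 2999--3002.

\bibitem{CL} M.~Chebunin and G.~Last (2024). On the uniqueness of the infinite cluster and the cluster density in the Poisson driven random connection model. arXiv:2403.17762.

\bibitem{ER} P.~Erd\H os and A.~R\'enyi (1960). On the evolution of random graphs. \emph{Publ. Math. Inst. Hungar. Acad. Sci.} \textbf{5}, 17--61.

\bibitem{Gouere} J.-B.~Gou\'er\'e (2026). On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.

\bibitem{Grimmett} G.~Grimmett (1999). \emph{Percolation}. Second edition, Springer, Berlin.

\bibitem{HRY} J.~H{\aa}stad, A.~Razborov and A.~Yao (1995). On the shrinkage exponent for read-once formulae. \emph{Theoret. Comput. Sci.} \textbf{141}, 269--282.

\bibitem{H20} T.~Hutchcroft (2020). Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} \textbf{48}, 1352--1371.

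\bibitem{H21} T.~Hutchcroft (2021). Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} \textbf{181}, 533--570.

\bibitem{KK} N.~Keller and G.~Kindler (2013). Quantitative relation between noise sensitivity and influences. \emph{Combinatorica} \textbf{33}, 45--71.

\bibitem{Kesten} H.~Kesten (1981). Analyticity properties and power law estimates of functions in percolation theory. \emph{J. Statist. Phys.} \textbf{25}, 717--756.

\bibitem{KN} G.~Kozma and S.~Nitzan (2024). A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

\bibitem{LNS} G.~Last, F.~Nestmann and M.~Schulte (2021). The random connection model and functions of edge-marked Poisson processes: second order properties and normal approximation. \emph{Ann. Appl. Probab.} \textbf{31}, 128--168.

\bibitem{LP} G.~Last and M.~Penrose (2017). \emph{Lectures on the Poisson Process}. Cambridge University Press.

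\bibitem{Newman} C.~M.~Newman (1986). Some critical exponent inequalities for percolation. \emph{J. Statist. Phys.} \textbf{45}, 359--368.

\bibitem{Penrose91} M.~D.~Penrose (1991). On a continuum percolation model. \emph{Adv. in Appl. Probab.} \textbf{23}, 536--556.

\bibitem{OneArm} \emph{Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher} (2026). Preprint, arXiv:2612.24674.

\bibitem{SS} O.~Schramm and J.~E.~Steif (2010). Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} \textbf{171}, 619--672.

\bibitem{SE} M.~F.~Sykes and J.~W.~Essam (1964). Exact critical percolation probabilities for site and bond problems in two dimensions. \emph{J. Math. Phys.} \textbf{5}, 1117--1127.

\end{thebibliography}

\end{document}
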